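\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rec}{rec}

\title{Sen operators and nilpotent Galois groups of local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

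\begin{abstract}
We compute the images of the upper ramification groups in any $p$-adic representation of the Galois group of a $p$-adic field, beyond a bound depending only on the dimension and the ramification index. They are the exponentials of lattices read off from the Sen operator. This makes Sen's theorem on $p$-adic Lie extensions exact and uniform. We then measure how much of a $p$-adic field $K$ is remembered by the filtered class $c$ quotient of its Galois group. This quotient determines $O_K/p^N$ for $N=\log_pc-O(1)$, and if $\mu_p(K)=\{1\}$ it is determined by $O_K/p^N$ for $N=\log_pc+O(1)$. Thus $K$ can be recovered from a nilpotent quotient whose class is proportional to its wild ramification index, and no bounded class suffices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$. A \emph{$p$-adic field} is a finite extension $K$ of $\Q_p$. Pagano \cite{Pa} classified the unit filtrations of such fields, and hence the ramification filtrations of their abelianized Galois groups. The answer is a combinatorial object, a jump set, which many fields share. At the other extreme, Mochizuki \cite{Mo} showed that the whole filtered Galois group determines $K$. This paper concerns two families of quotients lying between these extremes.

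We write $O_K$, $\mm_K$, $e=e_K$, $f=f_K$ and $\dd_K$ for the ring of integers, the maximal ideal, and the ramification index, residue degree and different over $\Q_p$. The absolute Galois group is $G_K$, and $G_K^u$, for $u>0$, are its upper ramification groups, numbered as in \cite{LF}. Let $C$ be the completed algebraic closure of $\Q_p$, with valuation normalized by $v(p)=1$, and let $\chi$ be the $p$-adic cyclotomic character.

\subsection{Two questions}

\subsubsection{Linear quotients}
The classification in \cite{Pa} rests on the \emph{shift}
\[
\rho(i)=\min\{pi,\,i+e\}.
\]
The $p$-th powers of the unit group $U^i=1+\mm_K^i$ lie in $U^{\rho(i)}$, and they fill $U^{i+e}$ as soon as $i>e/(p-1)$. Sen \cite{Sen72} proved a non-abelian analogue. Let $\tau\colon G_K\to\GL(V)$ be a continuous representation on a finite-dimensional $\Q_p$-vector space. Then $\tau(G_K^{u+e})=\tau(G_K^u)^p$ for large $u$, and the ramification filtration agrees with the congruence filtration up to a bounded error. The theorem does not identify the groups, and its constants depend on $\tau$.

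\medskip
\textbf{Question (1)} What are the groups $\tau(G_K^u)$, and from which $u$ on are they regular?

\subsubsection{Nilpotent quotients}
Let $G_K[c]$ be the largest pro-$p$ quotient of $G_K$ of nilpotency class at most $c$, filtered by the images of the $G_K^u$. An isomorphism $G_K[c]\simeq G_{K'}[c]$ is always required to match the filtrations. The case $c=1$ is the one described by jump sets.

\medskip
\textbf{Question (2)} What does $G_K[c]$ know about $K$?

\subsection{Main results}

\subsubsection{Answer to question (1)}
Let $\Theta\in\End(V)\otimes C$ be the Sen operator of $\tau$, recalled in Section \ref{sec:sen}. Its eigenvalues are the generalized Hodge--Tate weights, and $\Theta=1$ for $\tau=\chi$. As $\lambda$ runs over the $\Q_p$-linear forms on $\End(V)$, the numbers $\lambda(\Theta)$ form a finite-dimensional $\Q_p$-subspace of $C$. Choose a basis $\theta_1,\dots,\theta_r$ of it that is orthogonal, meaning that $v(\sum a_i\theta_i)=\min_i v(a_i\theta_i)$ for $a_i\in\Q_p$. Then $\Theta=\sum\theta_iX_i$ with linearly independent $X_i\in\End(V)$. Put
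\[
s_K(u)=\frac{u+1}{e}+v(\dd_K),\qquad
\Lambda_u=\bigoplus_{i=1}^r p^{\lceil v(\theta_i)+s_K(u)\rceil-1}\,\Z_pX_i .
\]
This lattice does not depend on the basis, since it is characterized by
\begin{equation}\label{eq:polar}
\lambda(\Lambda_u)\subseteq\Z_p\iff v(\lambda(\Theta))+s_K(u)>0 .
\end{equation}

\begin{theorem}\label{thm:A}
Let $K$ be a $p$-adic field and let $\tau$ be a continuous representation of $G_K$ of dimension $d$ over $\Q_p$. Then
\[
\tau(G_K^u)=\exp(\Lambda_u)\qquad\text{for all }u\geq(4\log_2d+15)\,e .
\]
\end{theorem}

No hypothesis from $p$-adic Hodge theory is made on $\tau$. Any bound of this kind must grow like $e\log d$, see Remark \ref{rem:sharp}. For a $G_K$-stable lattice $T\subset V$, let $v_T(\Theta)$ be the least valuation of a matrix entry of $\Theta$ in a basis of $T$.

\begin{corollary}\label{cor:break}
The largest upper ramification break of $T/p^nT$ is
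\[
e\bigl(n-v_T(\Theta)-v(\dd_K)\bigr)-1
\]
whenever this number is at least $(4\log_2d+15)e$. Moreover one always has
$v_T(\Theta)+v(\dd_K)>-4\log_2d-10$.
\end{corollary}

\subsubsection{Answer to question (2)}
Multiplying the class by $p$ reveals one more $p$-adic digit of $O_K$.

\begin{theorem}\label{thm:B}
Let $K,K'$ be $p$-adic fields and let $c,N$ be positive integers.
\begin{itemize}
\item[(a)] If $c\geq p^{N+21}$ and $G_K[c]\simeq G_{K'}[c]$, then the rings $O_K/p^N$ and $O_{K'}/p^N$ are isomorphic.
\item[(b)] Suppose that $\mu_p(K)=\{1\}$. If $c\leq p^{N-18}$ and $O_K/p^N\simeq O_{K'}/p^N$, then $G_K[c]\simeq G_{K'}[c]$.
\item[(c)] Suppose that $\#\mu_{p^\infty}(K)\leq p^m$. If $N$ exceeds a bound depending only on $p,c,m$, and $O_K/p^N\simeq O_{K'}/p^N$, then $G_K[c]\simeq G_{K'}[c]$.
\end{itemize}
\end{theorem}

As in the abelian theory, roots of unity make a real difference: (b) is false without its hypothesis, see Proposition \ref{prop:roots}. Let $w_K=p^{v(e_K)}$ be the wild ramification index.

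\begin{theorem}\label{thm:C}
\emph{(a)} If $c\geq p^{24}w_K$ and $G_K[c]\simeq G_{K'}[c]$, then $K\simeq K'$.

\emph{(b)} For every $p$ and $c$ there are non-isomorphic $p$-adic fields $K,K'$ with $G_K[c]\simeq G_{K'}[c]$. If $p$ is odd, $w_K$ can be taken to be any power of $p$ with $c\leq p^{-18}w_K$.
\end{theorem}

So for odd $p$ the class needed to recover a field is, in the worst case and up to a constant factor, its wild ramification index.

\subsection{Further questions}
We have not optimized the constants, and Theorem \ref{thm:A} says nothing about $u$ below its bound. We do not know the true order of growth of the bound in Theorem \ref{thm:B}(c). When $\mu_p\subset K$, it would be interesting to describe $G_K[c]$ by a truncation of $O_K$ together with a non-abelian jump set, recording the position of the Demushkin relation in the filtration.

\subsection{Comparison with the literature}
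For abelian $\tau$, the formula of Theorem \ref{thm:A} is essentially local class field theory. In general, Sen \cite{Sen72} proved the periodicity for unspecified large $u$; Upton \cite{Up} deduces from it the growth of discriminants in Lie towers. Sen also showed \cite{Sen73,Sen80} that $\Theta$ determines the Lie algebra of the image of inertia. As far as we know, both the identification of the individual ramification groups and the existence of a bound independent of $\tau$ are new. The approximation step in the proof of Theorem \ref{thm:exact} comes from Sen's work on the Lie algebra. He uses it to show that a linear form vanishes, and we use it to compute a conductor. The tool for this, Lemma \ref{lem:rec}, is a finite-level version of the explicit reciprocity law for $\Z_p(1)$, see \cite{Ka}.

Mochizuki's theorem was extended by Abrashkin \cite{Ab1} to the maximal pro-$p$ quotient, and Hyeon \cite{Hy} showed that the filtered metabelian quotient determines $K$. Neither quotient is nilpotent. The proof of Theorem \ref{thm:C}(a) uses only the metabelian quotient of $G_K[c]$, so it sharpens both statements as regards the isomorphism class of $K$. We borrow from \cite{Mo} the idea of recovering additive Galois modules from unit filtrations. Abrashkin \cite{Ab2} has described filtered quotients of period $p^M$ and class less than $p$ when $\mu_{p^M}\subset K$. For number fields, Koymans and Pagano \cite{KP} showed that the class two quotient of the Galois group does not determine the field.

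\section{The shift in abelian layers}

Here we collect what class field theory says about the groups $G_K^u$. We write $G=G_K$ and use the shift $\rho$ for all positive real arguments.

The following facts are in \cite[Chapters IV, XIV, XV]{LF}. For a $p$-adic field $F$ and real $t>0$, the reciprocity map $\rec_F$ sends $U_F^t=1+\mm_F^{\lceil t\rceil}$ onto the image of $G_F^t$ in $G_F^{\rm ab}$. We normalize it so that $\chi(\rec_Fz)=N_{F/\Q_p}(z)$ for units $z$. If $F/K$ is finite Galois with Herbrand function $\psi=\psi_{F/K}$, then $G_F^{\psi(w)}=G_F\cap G^w$. If moreover $G^u$ fixes $F$, then for $w\geq u$
\begin{equation}\label{eq:psi}
\psi(w)=\psi(u)+\frac{e_F}{e}(w-u),\qquad s_F(\psi(w))=s_K(w).
\end{equation}
The second equality is Hilbert's formula for the different.

\begin{lemma}\label{lem:ab}
Let $u,\delta>0$. Let $A$ be an abelian quotient of $G^u$ by a closed normal subgroup of $G$, written additively, and let $A^w$ be the image of $G^w$ for $w\geq u$. Then $pA^{u+\delta}\subseteq A^{u+\rho(\delta)}$. If $\delta>e/(p-1)$, then $pA^{u+\delta}=A^{u+\delta+e}$.
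\begin{proof}
By passing to finite quotients, we may assume that $A$ is the $u$-th ramification group of a finite Galois extension of $K$. Let $F$ be its fixed field. Then $A^w$ is the image of $U_F^{\psi(w)}$. Put $t=\psi(u+\delta)$. By \eqref{eq:psi} we have $pt\geq\psi(u+p\delta)$ and $t+e_F=\psi(u+\delta+e)$. The $p$-th powers of $U_F^t$ lie in $U_F^{\min\{pt,t+e_F\}}$, which gives the inclusion. If $\delta>e/(p-1)$, then $t>e_F/(p-1)$, and these powers fill $U_F^{t+e_F}$.
\end{proof}
\end{lemma}

Let $\Phi$ denote the Frattini subgroup of a pro-$p$ group. Taking $A=G^u/\Phi(G^u)$ and iterating gives
\begin{equation}\label{eq:frattini}
G^w\subseteq\Phi^k(G^u)\qquad\text{for }w>u+2ke .
\end{equation}

\begin{lemma}\label{lem:mod}
Let $\Lambda$ be a free $\Z_p$-module of rank $n$ with a continuous action of $G$.

\emph{(a)} $G^w$ acts trivially on $\Lambda/p\Lambda$ for $w>2e\lceil\log_2n\rceil$.

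\emph{(b)} If $G^u$ acts trivially on $\Lambda/p\Lambda$, then $G^w$ acts trivially on $\Lambda/p^6\Lambda$ for $w>u+10e$.
\begin{proof}
For $\epsilon>0$ the pro-$p$ group $G^\epsilon$ acts on $\Lambda/p\Lambda$ through $1+\mathfrak n$, where $\mathfrak n$ is the algebra of strictly triangular matrices in a suitable basis. We have $\Phi(1+\mathfrak n^a)\subseteq1+\mathfrak n^{2a}$, and also $\Phi(1+p^a\End\Lambda)\subseteq1+p^{a+1}\End\Lambda$ for $a\geq1$. Now apply \eqref{eq:frattini}.
\end{proof}
\end{lemma}

\section{The shift in linear quotients}

In this section we make Sen's periodicity uniform. Let $\tau\colon G\to\GL(V)$ be a continuous representation of dimension $d$, and let $G$ act on $\End(V)$ by conjugation. A \emph{stable module} is a finitely generated $G$-stable $\Z_p$-submodule of $V$ or of $\End(V)$.

\begin{definition}
We call $\tau$ \emph{small at} $u_0>0$ if $G^{u_0}$ acts trivially on $\Lambda/p^6\Lambda$ for every stable module $\Lambda$.
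\end{definition}

Stable modules have rank at most $d^2$. So Lemma \ref{lem:mod} shows that
\begin{equation}\label{eq:small}
\text{every $\tau$ is small at }(4\log_2d+12)e .
\end{equation}
Assume that $\tau$ is small at $u_0$, and fix a stable lattice $T\subset V$. For $u\geq u_0$ let $M_u\subseteq p^6\End(T)$ be the $\Z_p$-span of $\log\tau(G^u)$. It is a stable module. Brackets of modules denote $\Z_p$-spans of Lie brackets.

\begin{proposition}\label{prop:lattice}
We have
\begin{equation}\label{eq:bracket}
[M_{u_0},\Lambda]\subseteq p^6\Lambda\qquad\text{for every stable module }\Lambda\subset\End(V).
\end{equation}
For $u\geq u_0$ we have $\tau(G^u)=\exp(M_u)$, and $\log\tau$ induces a surjective homomorphism $G^u\to M_u/p^{-1}[M_u,M_u]$.
\begin{proof}
For $g\in G^{u_0}$, the operator $\operatorname{ad}(\log\tau(g))$ is the logarithm of conjugation by $\tau(g)$, which is the identity on $\Lambda/p^6\Lambda$. This gives \eqref{eq:bracket}.

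Put $M=M_u$. The degree $n$ term of the Campbell--Hausdorff series is a combination of brackets of length $n$, with coefficients of valuation at least $-(n-1)/(p-1)$, see \cite[II, \S8]{Bo}. By \eqref{eq:bracket}, brackets of length $n\geq2$ in $M$ lie in $p^{6(n-2)}[M,M]$. Hence $\exp M$ is a pro-$p$ group, and $\log$ induces a homomorphism from it onto $M/p^{-1}[M,M]$, and so onto $M/pM$. The kernel $\exp(pM)$ of the latter consists of $p$-th powers. The closed subgroup $\tau(G^u)$ surjects onto $M/pM$ by the definition of $M$. It therefore surjects onto the Frattini quotient of $\exp M$, and equals $\exp M$.
\end{proof}
\end{proposition}

Lemma \ref{lem:ab} now gives periodicity modulo commutators. The difficulty is that $M_u$ could be much larger than $M_{u+e}$, so that these commutators are not negligible. We exclude this by an iteration with shrinking steps.

\begin{theorem}\label{thm:period}
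If $\tau$ is small at $u_0$, then $M_{w+e}=pM_w$ for all $w\geq u_0+3e$.
\begin{proof}
Enlarging $u_0$, we may assume that $w=u_0+3e$. Put
\[
\Lambda=M_w,\qquad u_i=u_0+e(p^{-1}+\dots+p^{-i}),\qquad N_i=M_{u_i}.
\]
Apply Lemma \ref{lem:ab} to $A=N_l/p^{-1}[N_l,N_l]$ and $\delta=ep^{-l-1}$. Since $\rho^{l+3}(\delta)=3e$ and $u_l+3e\geq w$, we get
\begin{equation}\label{eq:step}
p^{l+3}N_{l+1}\subseteq\Lambda+p^{-1}[N_l,N_l].
\end{equation}
We claim that for all $i\geq0$
\begin{equation}\label{eq:claim}
[N_i,N_i]\subseteq p^3\Lambda+p^{6+2i}N_0 .
\end{equation}
For $i=0$ this follows from \eqref{eq:bracket}. Let $i\geq1$, and assume the claim for all $l<i$. By \eqref{eq:step},
\[
N_i\subseteq N_{l+1}\subseteq p^{-l-3}\Lambda+p^{l+2}N_0\qquad(0\leq l<i).
\]
Choose a basis $(b_\alpha)$ of $N_0$ such that $\Lambda=\bigoplus p^{\sigma_\alpha}\Z_pb_\alpha$, with $0\leq\sigma_\alpha\leq\infty$. Then $N_i\subseteq\bigoplus p^{h(\sigma_\alpha)}\Z_pb_\alpha$, where $h$ is the non-decreasing function
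\[
h(\sigma)=\max\Bigl\{0,\ \max_{0\leq l<i}\min\{\sigma-l-3,\ l+2\}\Bigr\}.
\]
This function satisfies
\begin{equation}\label{eq:h}
2h(\sigma)+6\geq\min\{\sigma+3,\ 6+2i\}.
\end{equation}
Indeed, this is clear for $\sigma\leq3$. Otherwise take the largest $l<i$ with $\sigma\geq2l+4$. Then $h(\sigma)\geq l+1$, and the right side of \eqref{eq:h} is at most $2l+8$.

Now let $\sigma=\sigma_\alpha\leq\sigma_\beta$. By \eqref{eq:bracket}, $[b_\alpha,b_\beta]$ lies in $p^6N_0$. If $\sigma$ is finite it also lies in $p^{6-\sigma}\Lambda$, because $p^\sigma b_\alpha\in\Lambda$. So the bracket of $p^{h(\sigma_\alpha)}b_\alpha$ and $p^{h(\sigma_\beta)}b_\beta$ lies in $p^{2h(\sigma)+6}N_0$, and for finite $\sigma$ in $p^{2h(\sigma)+6-\sigma}\Lambda$. By \eqref{eq:h} it lies in $p^{6+2i}N_0$ or in $p^3\Lambda$. This proves \eqref{eq:claim}.

Put $u=u_0+e$. Then $M_u\subseteq N_i$ for all $i$, so \eqref{eq:claim} shows that $D=p^{-1}[M_u,M_u]$ is contained in $p^2M_w$. Lemma \ref{lem:ab}, with $A=M_u/D$ and $\delta=2e$, gives $pM_w+D=M_{w+e}+D$. Hence $M_{w+e}\subseteq pM_w$ and $pM_w=M_{w+e}+p^2M_w$. Nakayama's lemma finishes the proof.
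\end{proof}
\end{theorem}

\section{The Sen operator}\label{sec:sen}

We now identify the lattices $M_u$. We need three classical results. Here $F$ is any $p$-adic field.

\smallskip
\emph{Ax's theorem} \cite{Ax}. If $y\in C$ and $v(gy-y)\geq t$ for all $g\in G_F$, then there is $y_0\in F$ with $v(y-y_0)\geq t-2$.

\emph{Tate's theorem} \cite{Ta}. The $F$-vector space $H^1(G_F,C)$ has basis $\log\chi$.

\emph{Sen's theorem} \cite{Sen80}. Fix a basis of $V$. There are $m_0\geq2$, $P\in\GL_d(C)$ and a matrix $\Theta_0$ over $K(\mu_{p^{m_0}})$ such that
\begin{equation}\label{eq:sen}
\tau(g)\,g(P)=P\exp\bigl(\log\chi(g)\,\Theta_0\bigr)\qquad\text{whenever }\chi(g)\equiv1\bmod p^{m_0}.
\end{equation}
The \emph{Sen operator} is $\Theta=P\Theta_0P^{-1}$.

\begin{lemma}\label{lem:rec}
Let $a_i\colon G_F\to\Z/p^n$ be finitely many characters and let $x_i\in O_F$. Suppose that there is $y\in O_C$ with
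\[
\sum_ix_ia_i(g)\equiv gy-y\pmod{p^nO_C}\qquad\text{for all }g\in G_F.
\]
Then $\sum_ia_i\bigl(\rec_F\exp(p^2x_i)\bigr)=0$.
\begin{proof}
Let $O$ be the ring of integers of $\overline F$. Put $E=1+p^2O$ and $\tilde E=\{z\in\overline F^*:z^{p^n}\in E\}$. The map $z\mapsto p^{-2}\log(z^{p^n})$ gives an exact sequence of discrete $(\Z/p^n)[G_F]$-modules
\[
0\to\mu_{p^n}\to\tilde E/E\to O/p^n\to0 .
\]
The connecting map $\partial$ sends $x\in O_F$ to the Kummer class of $\exp(p^2x)$. By hypothesis $\sum x_i\cup a_i=0$ in $H^1(G_F,O/p^n)$. Applying $\partial$ gives $\sum\partial x_i\cup a_i=0$ in $H^2(G_F,\mu_{p^n})=\Z/p^n$. Up to a universal sign, the cup product of the Kummer class of $z$ with $a$ is $a(\rec_Fz)$, see \cite[XIV]{LF}.
\end{proof}
\end{lemma}

For $b\in F$, real $t$ and $k\in\Z$, the definition of the different gives
\begin{equation}\label{eq:trace}
\Tr_{F/\Q_p}\bigl(b\,\mm_F^{\lceil t\rceil}\bigr)\subseteq p^k\Z_p\iff v(b)+s_F(t)>k .
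\end{equation}

\begin{theorem}\label{thm:exact}
If $\tau$ is small at $u_0$, then $M_w=\Lambda_w$ for all $w\geq u_0+3e$.
\begin{proof}
Use a basis of $T$ as the basis of $V$. By \eqref{eq:polar} it suffices to prove, for every linear form $\lambda$ and every $k\in\Z$, that
\begin{equation}\label{eq:goal}
\lambda(M_w)\subseteq p^k\Z_p\iff v(\lambda(\Theta))+s_K(w)>k .
\end{equation}
After scaling, we may assume that $\lambda$ is integral on $\End(T)$ and that $v(\lambda(\Theta))\geq0$.

Let $m$ be large, and let $F$ be the field cut out by $T/p^mT$ and $\mu_{p^m}$. We write $O(p^m)$ for terms whose entries have valuation at least $m$ minus a constant independent of $m$ and $g$.

For $g\in G_F$, equation \eqref{eq:sen} gives $g(P)=P+O(p^m)$. By Ax's theorem we can write $P=(1+B)P_m$ with $P_m\in\GL_d(F)$ and $B=O(p^m)$. The matrix $\Theta_m=P_m\Theta_0P_m^{-1}$ has entries in $F$, and $\Theta_m=\Theta+O(p^m)$. Now \eqref{eq:sen} becomes
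\[
\tau(g)(1+gB)=(1+B)\exp(\log\chi(g)\,\Theta_m),
\]
and therefore
\[
\log\tau(g)-\log\chi(g)\,\Theta_m=B-gB+O(p^{2m})\qquad(g\in G_F).
\]
Put $\phi=\lambda\circ\log\tau$ and $b=\lambda(\Theta_m)$. For large $m$ we have $b\in O_F$ and $\lambda(B)\in O_C$. There is an integer $n$, with $2m-n$ bounded, such that $\phi\bmod p^n$ is a character of $G_F$ and
\[
\phi(g)-b\log\chi(g)\equiv\lambda(B)-g\lambda(B)\pmod{p^nO_C}.
\]
Multiply this by an element of $O_F$ and apply Lemma \ref{lem:rec}. Since $\log\chi(\rec_F\exp x)=\Tr_{F/\Q_p}(x)$, we obtain
\begin{equation}\label{eq:phi}
\phi(\rec_F\exp x)\equiv\Tr_{F/\Q_p}(bx)\pmod{p^n}\qquad(x\in p^2O_F).
\end{equation}

By Theorem \ref{thm:period}, applied to $\tau$ and to $\chi$, there is a positive integer $k_0$, independent of $m$, with the following property. If $j=m+k_0$ and $u=w+je$, then $G^{u-2e}$ fixes $F$. By \eqref{eq:psi} we have $G^u=G_F^t$, where $t\geq2e_F$ and $s_F(t)=s_K(w)+j$. So by \eqref{eq:phi} the modules
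\[
p^j\lambda(M_w)=\lambda(M_u)=\phi(G_F^t)\qquad\text{and}\qquad\Tr_{F/\Q_p}\bigl(b\,\mm_F^{\lceil t\rceil}\bigr)
\]
have the same image in $\Z/p^n$. For large $m$ we have $0\leq k+j\leq n$. Then \eqref{eq:trace} shows that $\lambda(M_w)\subseteq p^k\Z_p$ if and only if $v(b)+s_K(w)>k$. As $m\to\infty$ we have $b\to\lambda(\Theta)$, and \eqref{eq:goal} follows.
\end{proof}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:break}]
The theorem follows from \eqref{eq:small}, Proposition \ref{prop:lattice} and Theorem \ref{thm:exact}. For $u\geq(4\log_2d+15)e$, the group $G^u$ acts trivially on $T/p^nT$ if and only if $\Lambda_u\subseteq p^n\End(T)$. By \eqref{eq:polar} this means $v_T(\Theta)+s_K(u)>n$, which gives the formula for the break. By \eqref{eq:small} the condition holds for $n=6$ and $u=(4\log_2d+15)e$, which gives the bound on $v_T(\Theta)$.
\end{proof}

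\begin{remark}\label{rem:sharp}
Let $\tau$ be the permutation representation on the $p^k$-th roots of a uniformizer of $K$, and let $F$ be the field they generate. Then $d=p^k$, $\Theta=0$ and $v(\dd_F)-v(\dd_K)\geq k$. If $G^u$ fixes $F$, then \eqref{eq:psi} gives $u>ke-1$. So the bound in Theorem \ref{thm:A} cannot be lowered to $e\log_pd-1$.
\end{remark}

We record the abelian case for later use. For a continuous homomorphism $a\colon G_K\to\Z_p$, define $\theta(a)\in K$ by
\[
a(\rec_Kz)=\Tr_{K/\Q_p}(\theta(a)\log z)\qquad(z\in U_K^1).
\]

\begin{lemma}\label{lem:theta}
The cocycle $a-\theta(a)\log\chi$ is a coboundary in $C$.
\begin{proof}
By Tate's theorem, $a-b\log\chi$ is a coboundary for some $b\in K$. Multiply by a sufficiently small $x\in O_K$ and apply Lemma \ref{lem:rec} for all $n$. This gives $\Tr(\theta(a)p^2x)=\Tr(bp^2x)$ for all small $x$, so $b=\theta(a)$.
\end{proof}
\end{lemma}

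\section{Nilpotent quotients of close fields}

This section proves parts (b) and (c) of Theorem \ref{thm:B}. Write $\cG=G_K[c]$ and $\cG'=G_{K'}[c]$, and let $\gamma_i$ denote the lower central series.

Suppose that $O_K/p^N\simeq O_{K'}/p^N$. Then $K$ and $K'$ have the same $e$ and $f$. Deligne's theorem \cite{De} provides an isomorphism
\begin{equation}\label{eq:deligne}
G_K/G_K^{Ne}\simeq G_{K'}/G_{K'}^{Ne}
\end{equation}
preserving the upper numbering. The plan is to lift it to $\cG$, and then to propagate the filtration by the shift.

\subsection{Fields without $p$-th roots of unity}
Suppose that $\mu_p(K)=\{1\}$, so that $p$ is odd. We use two results.

Perrin-Riou \cite{PR} proved that ordinary representations are semistable. In particular this applies to a representation filtered with graded pieces $\Q_p(i)^{d_i}$, the twist $i$ increasing as one passes to smaller subrepresentations.

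Caruso and Liu \cite{CL} proved the following, which we state in our numbering. Let $p$ be odd, and let $T$ be a lattice in a semistable representation with Hodge--Tate weights in $[0,r]$. Write $r/(p-1)=p^\alpha\beta$, with $\alpha\in\Z_{\geq0}$ and $1/p<\beta\leq1$. Then $G_K^u$ acts trivially on $T/pT$ for $u>e(1+\alpha+\max\{\beta,1/(p-1)\})$.

\begin{lemma}\label{lem:unip}
Let $\mu_p(K)=\{1\}$, and let $M$ be a finite $\F_p[G_K]$-module filtered with $2c+1$ graded pieces on which $G_K$ acts trivially. Then $G_K^u$ acts trivially on $M$ for $u>e(2+\lceil\log_p2c\rceil)$.
\begin{proof}
We lift $M$ to a lattice whose graded pieces are sums of $\Z_p(i(p-1))$, for $0\leq i\leq2c$, in the ordinary order. This is done by induction on the length of the filtration. Let $M'\subseteq M$ be the first step, with $M/M'$ trivial. Let $T'$ be a lift of $M'$, twisted once more by $\chi^{p-1}$. As $H^2(G_K,\F_p)=0$, we have $H^2(G_K,T')=0$. So $H^1(G_K,T')\to H^1(G_K,M')$ is onto, and the extension $M$ lifts. Now apply the two results above with $r=2c(p-1)$.
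\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:B}\emph{(b)}]
Let $\mathcal F$ and $\mathcal F'$ be the maximal pro-$p$ quotients of $G_K$ and $G_{K'}$. Such a group is free of rank $ef+1$ if the field does not contain $\mu_p$, and needs $ef+2$ generators otherwise \cite[II, \S5]{GC}. By \eqref{eq:frattini}, the isomorphism \eqref{eq:deligne} identifies the Frattini quotients. So $\mu_p(K')=\{1\}$ and both groups are free of the same rank. Hence \eqref{eq:deligne} lifts to a surjection $\mathcal F\to\mathcal F'$, which must be an isomorphism. The induced isomorphism $\cG\to\cG'$ carries $\cG^u$ onto $\cG'^u$ for $u\leq Ne$.

Let $J$ be the augmentation ideal of $\Z_p[[\mathcal F]]$, and put $V=\Q_p\otimes\Z_p[[\mathcal F]]/J^{c+1}$. By the theorem of Magnus and Lazard \cite{La}, $V$ is a faithful representation of $\cG$. Both $V$ and $\End(V)$ have filtrations with at most $2c+1$ trivial graded pieces. By Lemmas \ref{lem:unip} and \ref{lem:mod}(b), $V$ is small at $e(\log_pc+14)$. By Theorem \ref{thm:period}, $\cG^{w+e}$ is the set of $p$-th powers of $\cG^w$ for all $w\geq e(\log_pc+17)$. The same holds for $\cG'$. Since $\log_pc+17\leq N-1$, the groups $\cG^u$ and $\cG'^u$ correspond for all $u$.
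\end{proof}

\subsection{Arbitrary fields}
In general $\cG$ has torsion, and we argue differently. Write $H^p$ for the closed subgroup generated by the $p$-th powers in a group $H$.

\begin{lemma}\label{lem:nilp}
For $s\geq1$ there is $k$, depending only on $p,c,s$, such that for all $K$ and all $w\geq ke$ the group $\cG^w/\cG^{w+se}$ is abelian and $\cG^{w+e}=(\cG^w)^p$.
\begin{proof}
Put $j=s+2c$. We first find $k'$, depending only on $p,c,j$, such that in a pro-$p$ group of class at most $c$ every $y$ with $y^{p^j}$ central commutes with $\Phi^{k'}$.

Let $E$ be the universal discrete group of class at most $c$ on generators $x,y$ with $y^{p^j}$ central. Its torsion subgroup is finite. Roots are unique in the quotient by it, so $y$ is central there. Hence $y$ has finitely many conjugates in $E$, and commutes with some power $x^a$, $a\geq1$. So in the pro-$p$ group $y$ commutes with all $p^l$-th powers, where $l=v(a)$. A group of exponent dividing $p^l$ and class at most $c$ has trivial $\Phi^{lc}$. Thus $k'=lc$ works.

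Now work modulo $\cG^{w+se}$, and put $u_i=w-2(c-i)e$. For $k$ large, \eqref{eq:frattini} gives $\cG^{u_1}\subseteq\Phi^{k'}(\cG)$. We show by induction that $\cG^{u_i}$ is abelian modulo $\gamma_{i+1}$, the case $i=1$ being clear. If this holds for $i$, then Lemma \ref{lem:ab} gives $y^{p^j}\in\gamma_{i+1}$ for all $y\in\cG^{u_{i+1}}$. So $y^{p^j}$ is central modulo $\gamma_{i+2}$, and there $y$ commutes with $\Phi^{k'}(\cG)\supseteq\cG^{u_{i+1}}$. The case $i=c$ is the first assertion.

For the second, enlarge $k$ so that $\cG^{w-2e}/\cG^{w+2e}$ is abelian for $w\geq ke$. Lemma \ref{lem:ab} gives $\cG^{w+e}=(\cG^w)^p\,\cG^{w+2e}$ for all such $w$. Iterating, and using $\bigcap_u\cG^u=1$, we get $\cG^{w+e}=(\cG^w)^p$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:B}\emph{(c)}]
If $N\geq2m+3$, Hensel's lemma transfers a root of unity of order $p^{m+1}$ from $K'$ to $K$. So $\#\mu_{p^\infty}(K')\leq p^m$ as well. Put $s=mc$, and let $k\geq2$ be given by Lemma \ref{lem:nilp} for $s+1$. Put $w_0=(k+1)e$, and assume that $N\geq k+1+s$.

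Let $w\geq w_0$, and let $\phi\colon G_K\to\cG'/\cG'^{w+se}$ be a homomorphism. We claim that there is a homomorphism $G_K\to\cG'/\cG'^{w+(s+1)e}$ that agrees with $\phi$ modulo $\cG'^w$.

The group $A=\cG'^w/\cG'^{w+(s+1)e}$ is finite abelian, and $p^sA$ is the image of $\cG'^{w+se}$. Through $\phi$ it is a $G_K$-module, filtered with $c$ trivial graded pieces. By local duality, $p^s$ kills $H^2(G_K,A)$. The obstruction to lifting $\phi$ lies in $H^2(G_K,p^sA)$, and its image in $H^2(G_K,A)$ is the obstruction to the claim. Since $G_K$ has cohomological dimension $2$, the map $p^s\colon H^2(G_K,A)\to H^2(G_K,p^sA)$ is onto. So that image is a multiple of $p^s$ and vanishes. This proves the claim.

Start from \eqref{eq:deligne}, and apply the claim for $w=w_0,w_0+e,\dots$. In the limit we get a homomorphism $\cG\to\cG'$ that agrees with \eqref{eq:deligne} modulo $\cG'^{w_0}$. It is onto by \eqref{eq:frattini}. By symmetry there is a surjection $\cG'\to\cG$. Finitely generated pro-$p$ groups are Hopfian, so our map is an isomorphism. It matches the filtrations up to $w_0$, and hence everywhere by Lemma \ref{lem:nilp}.
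\end{proof}

When $\mu_p\subset K$, the group $G_K[c]$ can see much further than $\log_pc$ digits.

\begin{proposition}\label{prop:roots}
For every $N\geq1$ there are $p$-adic fields $K,K'$ containing $\mu_p$ such that $O_K/p^N\simeq O_{K'}/p^N$, but $G_K[c]\not\simeq G_{K'}[c]$ for $c=N+17$.
\begin{proof}
If $\mu_p\subset K$, the group $G_K[c]$ determines $\chi\bmod p^c$. This is a finite form of a characterization due to Labute \cite{Lab}. Indeed, let $\eta$ be a character with values in $(1+p\Z)/p^c$. Crossed homomorphisms $G_K\to(\Z/p^c)(\eta)$ factor through $G_K[c]$, because $\Z/p^c\rtimes(1+p\Z)/p^c$ has class at most $c$. By the Euler characteristic formula and duality, their number is
\[
p^{c(ef+1)}\cdot\#H^0\bigl(G_K,(\Z/p^c)(\chi\eta^{-1})\bigr).
\]
This is maximal exactly when $\eta\equiv\chi\bmod p^c$.

By Theorem \ref{thm:A}, $\chi\bmod p^c$ is trivial on $G_K^{15e}$ if and only if $s_K(15e)>c$. Let $\varpi$ be a uniformizer of $\Q_p(\mu_p)$. Define $K$ and $K'$ over this field by $X^{p^{N+2}}-\varpi$ and $X^{p^{N+2}}+p^NX-\varpi$. Then $O_K/p^N\simeq O_{K'}/p^N$, while $v(\dd_K)\geq N+2$ and $v(\dd_{K'})<N+1$. So $s_K(15e)>N+17>s_{K'}(15e)$.
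\end{proof}
\end{proposition}

\section{Reading the ring inside a nilpotent quotient}

We turn to Theorem \ref{thm:B}(a). Put $n=N+17$, and fix an isomorphism $\iota\colon G_K[c]\to G_{K'}[c]$ with $c\geq p^{n+4}$. The idea is that a relation $x_0\theta(a_0)+x_1\theta(a_1)=0$ in $K$ makes the cocycle $x_0a_0+x_1a_1$ a coboundary. Modulo $p^n$ this is visible in $G_K[c]$, so the relation is transported to $K'$.

\subsection{Characters}
On abelianizations, $\iota$ maps $U_K^i$ onto $U_{K'}^i$ for all $i\geq1$. So $K$ and $K'$ have the same $e$ and $f$, and we may assume that $K\neq\Q_p$. The rule $\beta(\log z)=\log\iota(z)$ defines a $\Q_p$-linear isomorphism $\beta\colon K\to K'$. It maps $\mm_K^i$ onto $\mm_{K'}^i$ for large $i$, hence for all $i$. So it preserves valuations.

Let $\mathcal X=\Hom(G_K,\Z_p)$. For $a\in\mathcal X$, let $a'$ be the corresponding character of $G_{K'}$. Then $\Tr(\theta(a)x)=\Tr(\theta(a')\beta(x))$ for $x\in K$. So the number
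\[
\nu(a)=v(\theta(a))+v(\dd_K)
\]
satisfies $\nu(a')=\nu(a)$. The module $\theta(\mathcal X)$ is the dual $Y^\vee$ of $Y=\log U_K^1$ for the trace form. Since $p^2O_K\subseteq Y$, we have $\nu(a)\geq-2$.

Call a pair $(a_0,a)$ in $\mathcal X$ \emph{steep} if it maps $U_K^{e/2}$ onto $\Z_p^2$. In that case $(a_0',a')$ is steep too.

\begin{lemma}\label{lem:steep}
There is $a_0\in\mathcal X$ with $\nu(a_0)<1$ such that the $a$ for which $(a_0,a)$ is steep generate $\mathcal X$.
\begin{proof}
The image of $U_K^{e/2}$ in $Y/pY$ has dimension at least $ef-f(\lceil e/2\rceil-1)$, which is at least $2$ because $K\neq\Q_p$. So the image of the restriction map $\mathcal X\to\Hom(U_K^{e/2},\F_p)$ has dimension at least $2$. Take any $a_0$ with non-zero restriction. The $a$ for which $(a_0,a)$ is steep form the complement of a proper subgroup, so they generate $\mathcal X$. Finally $\log U_K^{e/2}\subseteq O_K$, so $\Tr(\theta(a_0)O_K)\not\subseteq p\Z_p$. This means that $\nu(a_0)<1$.
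\end{proof}
\end{lemma}

\begin{lemma}\label{lem:ratio}
The $\Z_p$-algebra $O_K$ is generated by ratios $\theta(a)/\theta(b)\in O_K$, with $a,b\in\mathcal X$ and $\nu(b)<6$.
\begin{proof}
Write $\mm=\mm_K$, and let $y_i$ be the $\F_p$-dimension of the image of $Y\cap\mm^i$ in $\mm^i/\mm^{i+1}$. We have $[Y:\mm^{e+1}]\leq[U_K^1:U_K^{e+1}]=p^{ef}$, so $\sum_{i\leq e}y_i\leq ef$. Split the integers from $-6e$ to $-1$ into $3e$ consecutive pairs. Some pair $\{i,i+1\}$ has $y_i+y_{i+1}\leq f/3$.

For any $l$, the dual of $Y+\mm^{l+1}$ is $Y^\vee\cap\dd_K^{-1}\mm^{-l-1}$, and $[Y+\mm^l:Y+\mm^{l+1}]=p^{f-y_l}$. So the image $S_l$ of this dual in $\dd_K^{-1}\mm^{-l-1}/\dd_K^{-1}\mm^{-l}$ has dimension $f-y_l$. For $l=i,i+1$ this exceeds $f/2$. Non-zero elements of these two spaces come from characters with $\nu<6$. The ratio of a lift from $S_{i}$ and a lift from $S_{i+1}$ is a uniformizer. For each non-zero $\omega$ in the residue field we have $S_i\cap\omega S_i\neq0$, so some ratio is a unit with residue $\omega$. These elements generate $O_K$.
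\end{proof}
\end{lemma}

\subsection{Steep towers}
Fix a steep pair $(a_0,a_1)$. Let $L_j$ be the field cut out by $(a_0,a_1)\bmod p^j$. It is totally ramified over $K$, with group $\Gamma=(\Z/p^j)^2$. Let $\hat L_j^*$ be the pro-$p$ completion of $L_j^*$, and let $J$ be the augmentation ideal of $\Z_p[\Gamma]$. For $t>0$ put
\[
W_j(t)=\{z\in L_j:v(z-1)\geq t\}.
\]

\begin{lemma}\label{lem:tower}
For every integer $m\geq1$ we have $J^{2(m+5)p^j}\hat L_j^*\subseteq W_j(m)$.
\begin{proof}
Let $\Gamma(k)$ be the subgroup of $p^k$-th powers. Steepness gives $\Gamma^{e/2}=\Gamma$. Since $\rho^k(e/2)\geq ke$, we get $\Gamma(k)\subseteq\Gamma^{ke}$ for $k\geq1$. For $w>(k+1)e$ the group $U_K^w$ consists of $p^k$-th powers, so $\Gamma^w\subseteq\Gamma(k)$. Hence for $2\leq k\leq j$
\[
\psi_{L_j/K}(ke)\geq\int_{(k-1)e}^{ke}[\Gamma:\Gamma^w]\,dw\geq ep^{2k-4}.
\]
So $\Gamma(k)$ lies in the lower ramification group of index $ep^{2k-4}$. This also holds for $k=0,1$, because $\Gamma=\Gamma_{e/2}$. As $e_{L_j}=ep^{2j}$, we obtain
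\begin{equation}\label{eq:level}
(\gamma^{p^k}-1)\hat L_j^*\subseteq W_j(p^{2k-2j-4})\qquad(\gamma\in\Gamma,\ 0\leq k\leq j).
\end{equation}

In $\Z[X]$, induction on $j$ shows that $(X-1)^{p^j}$ lies in the ideal generated by the $p^{j-k}(X^{p^k}-1)$ for $0\leq k\leq j$. Let $I\subseteq\Z_p[\Gamma]$ be the ideal generated by these elements at $X=\gamma$. Since $\gamma^{p^j}=1$, we have $I\subseteq(p)$. The ideal $I^2$ is generated by multiples of the elements $p^{2j-2k}(\gamma^{p^k}-1)$.

Raising to the $p$-th power maps $W_j(t)$ into $W_j(\min\{pt,t+1\})$. So \eqref{eq:level} gives $I^2\hat L_j^*\subseteq W_j(p^{-4})$, and then $I^{m+5}\hat L_j^*\subseteq W_j(m)$. Thus $(\gamma-1)^{(m+5)p^j}$ maps $\hat L_j^*$ into $W_j(m)$. Finally, if $\gamma_1,\gamma_2$ generate $\Gamma$, every monomial of degree $2(m+5)p^j$ in $\gamma_1-1$ and $\gamma_2-1$ is divisible by such a power.
\end{proof}
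\end{lemma}

Let $L_j'$ be the tower defined by $(a_0',a_1')$. We identify its Galois groups with those of the $L_j$ by means of the two pairs of characters.

\begin{proposition}\label{prop:beta}
Put $S=\sum_{j<n}p^jO_{L_j}$. There is a Galois-equivariant additive map $\tilde\beta\colon S\to O_{L_{n-1}'}/p^n$ that vanishes on $S\cap p^nO_C$ and agrees with $\beta$ on $O_K$.
\begin{proof}
Let $j<n$, and let $H_j$ be the image of $G_{L_j}$ in $G_K[c]$. By class field theory, $H_j^{\rm ab}$ is the quotient of $\hat L_j^*$ by the image of $\gamma_{c+1}(G_K)$. Since $\gamma_2(G_K)\subseteq G_{L_j}$, this image lies in $J^{c-1}\hat L_j^*$. We have
\[
2(n-j+7)p^j\leq16p^{n-1}\leq c-1 .
\]
So by Lemma \ref{lem:tower} the image lies in $W_j(n-j+2)$. The same holds for $K'$.

The image of $W_j(t)$ in $H_j^{\rm ab}$ is that of $G_K[c]^u\cap H_j$, where $\psi_{L_j/K}(u)=te_{L_j}$. The two towers have the same Herbrand functions, so $\iota$ respects these subgroups. It therefore identifies $W_j(2)/W_j(n-j+2)$ with its analogue for $L_j'$. Through $x\mapsto\exp(p^2x)$ we get equivariant isomorphisms
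\[
\beta_j\colon O_{L_j}/p^{n-j}\to O_{L_j'}/p^{n-j},
\]
with $\beta_0=\beta\bmod p^n$. The inclusion $L_{j-1}^*\subset L_j^*$ corresponds to the transfer, which commutes with $\iota$. So $\beta_j\equiv\beta_{j-1}\bmod p^{n-j}$ on $O_{L_{j-1}}$.

For $y_j\in O_{L_j}$, define $\tilde\beta(\sum p^jy_j)=\sum p^j\beta_j(y_j)$. We must check that this vanishes when $\sum_{j\leq k}p^jy_j\equiv0\bmod p^n$. We use induction on $k$, the case $k=0$ being clear. For $k\geq1$ put $x=-p^{-k}\sum_{j<k}p^jy_j$. Then $x\in O_{L_{k-1}}$ and $y_k\equiv x\bmod p^{n-k}$. Hence
\[
p^k\beta_k(y_k)\equiv p^{k-1}\beta_{k-1}(px)\pmod{p^n}.
\]
So we may drop $y_k$ and replace $y_{k-1}$ by $y_{k-1}+px$, without changing either sum modulo $p^n$.
\end{proof}
\end{proposition}

\subsection{Transporting the multiplication}
Fix $a_0$ as in Lemma \ref{lem:steep}. For $a\in\mathcal X$ put
\[
z_a=p^3\theta(a)/\theta(a_0),\qquad z_a'=p^3\theta(a')/\theta(a_0').
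\]
Both have valuation $3+\nu(a)-\nu(a_0)>0$.

\begin{proposition}\label{prop:mult}
For all $a\in\mathcal X$ and $x\in O_K$ we have $\beta(z_ax)\equiv z_a'\beta(x)\bmod p^{n-6}$.
\begin{proof}
The statement is additive in $a$, so we may assume that $(a_0,a)$ is steep. Put $a_1=a$, $x_0=z_ax$ and $x_1=-p^3x$. Then $x_0\theta(a_0)+x_1\theta(a_1)=0$. By Lemma \ref{lem:theta} there is $y\in C$ with
\[
gy-y=p^3\bigl(x_0a_0(g)+x_1a_1(g)\bigr)\qquad(g\in G_K).
\]
The right side is divisible by $p^{j+3}$ for $g\in G_{L_j}$. By Ax's theorem there are $y_j\in L_j$ with $v(y-y_j)\geq j+1$. Subtracting $y_0$, we may assume that $y_0=0$. Since $y_j-y_{j-1}\in p^jO_{L_j}$, we have $y_{n-1}\in S$. Moreover $y_{n-1}\equiv y\bmod p^n$.

Apply $\tilde\beta$, and let $y'$ lift $\tilde\beta(y_{n-1})$. We get
\[
gy'-y'\equiv p^3\bigl(\beta(x_0)a_0'(g)+\beta(x_1)a_1'(g)\bigr)\pmod{p^n}\qquad(g\in G_{K'}).
\]
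Put $\xi=\beta(x_0)\theta(a_0')+\beta(x_1)\theta(a_1')$. Multiplying the congruence by elements of $O_{K'}$ and using Lemma \ref{lem:rec}, we find $\Tr(p^5\xi O_{K'})\subseteq p^n\Z_p$. So $v(\xi)+v(\dd_{K'})\geq n-5$. Since $\nu(a_0')<1$, the element
\[
\xi/\theta(a_0')=\beta(z_ax)-z_a'\beta(x)
\]
has valuation greater than $n-6$.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:B}\emph{(a)}]
Let $R$ be the set of $\zeta\in O_K$ for which there is $\zeta'\in O_{K'}$ with
\[
\beta(\zeta x)\equiv\zeta'\beta(x)\pmod{p^N}\qquad\text{for all }x\in O_K.
\]
It is a $\Z_p$-subalgebra of $O_K$. Let $\zeta=\theta(a)/\theta(b)=z_a/z_b$ be a ratio as in Lemma \ref{lem:ratio}, and put $\zeta'=z_a'/z_b'$. Proposition \ref{prop:mult} gives
\[
z_b'\beta(\zeta x)\equiv\beta(z_ax)\equiv z_b'\zeta'\beta(x)\pmod{p^{n-6}}.
\]
We have $v(z_b')<3+6+2=11$ and $N=n-17$, so $\zeta\in R$. Hence $R=O_K$.

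Since $\beta(O_K)=O_{K'}$, the element $\zeta'$ is unique modulo $p^N$. The map $\zeta\mapsto\zeta'$ is a ring homomorphism $O_K\to O_{K'}/p^N$ with kernel $p^NO_K$. The rings $O_K/p^N$ and $O_{K'}/p^N$ have the same cardinality, so they are isomorphic.
\end{proof}

\section{The class needed to recover the field}

It remains to compare truncated rings with fields. We use the following form of Krasner's lemma.

\begin{lemma}\label{lem:krasner}
If $O_K/p^N\simeq O_{K'}/p^N$ with $N\geq v(e_K)+3$, then $K\simeq K'$.
\begin{proof}
The isomorphism identifies the residue fields, and is linear over their common ring of Witt vectors $W$. Let $E=\sum E_iX^i\in W[X]$ be the minimal polynomial of a uniformizer of $K$. Its root in $K$ corresponds to a uniformizer $\pi'$ of $K'$ with $v(E(\pi'))\geq N$. Write $E(\pi'(1+X))=\sum c_kX^k$.

For $k\geq1$ we have $c_k=\sum_{i=1}^e\binom ikE_i\pi'^i$, and the non-zero terms have distinct valuations modulo $\Z$. So $v(c_1)\leq v(e)+1$. As $\binom ik=\frac ik\binom{i-1}{k-1}$, we also have $v(c_k)\geq v(c_1)-v(k)$. Therefore $E(\pi'(1+p^2Z))/(p^2c_1)$ has integral coefficients, and is congruent modulo $p$ to $Z$ plus a constant. By Hensel's lemma $E$ has a root in $K'$. The two fields have the same degree, so they are isomorphic.
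\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Part (a) follows from Theorem \ref{thm:B}(a) with $N=v(e_K)+3$, together with Lemma \ref{lem:krasner}.

For (b), let $K$ and $K'$ be defined over $\Q_p$ by the Eisenstein polynomials
\[
X^{p^n}-p\qquad\text{and}\qquad X^{p^n}+p^nX-p .
\]
Then $w_K=p^n$ and $O_K/p^n\simeq O_{K'}/p^n$. The fields are not isomorphic, since $v(\dd_K)=n+1-p^{-n}$ and $v(\dd_{K'})=n$.

If $p$ is odd, then $p-1$ does not divide $e_K$, so $\mu_p(K)=\{1\}$. Theorem \ref{thm:B}(b) gives $G_K[c]\simeq G_{K'}[c]$ for $c\leq p^{n-18}$.

If $p=2$, then $2$ is not a square in $\Q_2(\mu_4)$ and $-4$ is a fourth power there. So $X^{2^n}-2$ remains irreducible over this field, by Capelli's criterion. Hence $\mu_{2^\infty}(K)=\{\pm1\}$. For fixed $c$ and large $n$, Theorem \ref{thm:B}(c) gives $G_K[c]\simeq G_{K'}[c]$.
\end{proof}

\end{document}
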